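\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{example}[thm]{Example}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\Zhat}{\widehat{\ZZ}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tor}{\mathrm{tors}}

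\begin{document}

\title[The Frey--Mazur conjecture over $K(d^\infty)$]{The Frey--Mazur conjecture over the compositum of all degree $d$ extensions of a complex function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Elliptic Curve, Torsion Points, Galois Representations, Function Fields}
\subjclass[2020]{Primary: 11G05, Secondary: 11F80, 14H30, 14H52.}

\begin{abstract}
Let $K$ be the function field of a complex curve and let $K(d^\infty)$ be the compositum of its extensions of degree $d$. We prove the Frey--Mazur conjecture over this infinite extension: two non-isotrivial elliptic curves over $K(d^\infty)$ with isomorphic $N$-torsion are isogenous once $N$ exceeds a constant depending only on $d$ and the gonality of $K$. The curves need not be defined over $K$. We deduce a uniform adelic open image theorem for products of elliptic curves, and uniform bounds for torsion subgroups and for transcendental Brauer groups of products and of their Kummer surfaces. All of these results hold over every Galois extension of $K$ of finite exponent.
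\end{abstract}

\maketitle

\section{Introduction}

Two basic theorems describe the Galois action on the torsion points of elliptic curves over a number field. Faltings \cite{faltings} showed that this action determines a curve up to isogeny. Serre \cite{serre} showed that it has open image when the curve has no complex multiplication, and that the actions on two such curves are almost independent unless the curves are geometrically isogenous. In both theorems the curves are fixed in advance, and one would like to know what remains true when they vary.

\begin{question}\label{question}
Let $L$ be a field. As $E,E_1,E_2$ range over the elliptic curves defined over $L$, is there a bound for
\begin{enumerate}
\item the order of $E(L)_\tor$,
\item the index of the image of the Galois representation attached to $E$,
\item the integers $N$ for which $E_1[N]\simeq E_2[N]$ although $E_1$ and $E_2$ are not isogenous?
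\end{enumerate}
\end{question}

One excludes curves with complex multiplication in (2), and over a function field one excludes isotrivial curves throughout. Over number fields, part (1) was settled by Mazur and Merel \cite{mazur,merel}. Part (2) is Serre's uniformity question and part (3) is the Frey--Mazur conjecture, and both are open even for $L=\QQ$.

Over the function field of a complex curve, parts (1) and (2) follow from the growth of the gonality of modular curves \cite{abramovich}. Part (1) has recently been extended to abelian varieties by Looper and Yap \cite{LY}; see also Gao and Gu \cite{GG}. Part (3) lies deeper than (1) and (2), since the relevant moduli spaces are surfaces. It was resolved by the following theorem.

\begin{thm}[Bakker, Tsimerman \cite{BT}]\label{thm:BT}
For each $D\geq 1$ there is a constant $p_0$ with the following property. Let $K$ be the function field of a complex curve of gonality at most $D$, and let $p>p_0$ be prime. Then non-isotrivial elliptic curves over $K$ with isomorphic $p$-torsion are isogenous.
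\end{thm}

All of these uniform results depend on a bound for the degree of a number field, or for its geometric counterpart, the gonality. A second line of work concerns fields of infinite degree.

\begin{defn}
For a field $K$ of characteristic $0$ and an integer $d\geq 1$, let $K(d^\infty)$ be the subfield of $\overline K$ generated by all extensions of $K$ of degree $d$. We say that a Galois extension has {\bfseries exponent $e$} if $\sigma^e=1$ for every $\sigma$ in its Galois group. Thus $K(d^\infty)/K$ has exponent $d!$.
\end{defn}

For $E/\QQ$, the possible groups $E(\QQ(2^\infty))_\tor$ were found by Laska, Lorenz and Fujita \cite{laska,fujita}, and the possible groups $E(\QQ(3^\infty))_\tor$ by Daniels, Lozano-Robledo, Najman and Sutherland \cite{DLNS}. Our starting point is the corresponding result for $\QQ(D_4^\infty)$, the extension of exponent $4$ generated by the number fields of generalized $D_4$-type.

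\begin{thm}[Daniels \cite{daniels}]
As $E$ ranges over the elliptic curves defined over $\QQ$, the group $E(\QQ(D_4^\infty))_\tor$ runs through exactly $24$ isomorphism classes of finite groups.
\end{thm}

These theorems do not answer Question \ref{question} for the infinite field, because they apply only to curves that come from the ground field. An arbitrary curve over $K(d^\infty)$ is defined over some finite extension of $K$, but there is no bound on the degree of that extension. The purpose of this article is to answer all three parts of Question \ref{question}, for all non-isotrivial curves over the infinite field, when the ground field is a complex function field.

In the next three statements, $K$ is the function field of a complex curve of gonality at most $D$, and $L/K$ is a Galois extension of exponent $e$, finite or infinite. We write $G_L$ for the absolute Galois group of $L$.

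\begin{thm}\label{thm:main}
There is a constant $N_0=N_0(e,D)$ with the following property. Let $E_1$ and $E_2$ be non-isotrivial elliptic curves over $L$. If $E_1[N]\simeq E_2[N]$ as $G_L$-modules for some integer $N>N_0$, then $E_1$ and $E_2$ are isogenous over $L$.
\end{thm}

Theorem \ref{thm:BT} is the case where $e=1$ and $N$ is prime. We do not use it, so we obtain a new proof. From Theorem \ref{thm:main} we deduce a uniform version of Serre's theorem for any number of curves.

\begin{thm}\label{thm:image}
For each $n\geq1$ there is a constant $B=B(n,e,D)$ with the following property. Let $E_1,\dots,E_n$ be non-isotrivial elliptic curves over $L$, no two of which are isogenous over $\overline L$. Then the image of the representation
\[
G_L\longrightarrow \SL_2(\Zhat)^n
\]
on their torsion points has index at most $B$.
\end{thm}

\begin{cor}\label{cor:torsion}
The following are bounded in terms of $e$ and $D$ alone:
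\begin{enumerate}
\item the order of $E(L)_\tor$ and the degrees of the cyclic $L$-isogenies of $E$, where $E/L$ is non-isotrivial;
\item the order of $\Br(X_{\overline L})^{G_L}$, where $X$ is $E_1\times E_2$ or its Kummer surface, and $E_1,E_2$ are non-isotrivial curves over $L$ that are not isogenous over $\overline L$.
\end{enumerate}
\end{cor}

\begin{example}
The field $\CC(t)(2^\infty)$ contains $\CC(t,\sqrt{t-1},\dots,\sqrt{t-r})$. This is the function field of a smooth complete intersection of $r-1$ quadrics in $\PP^r$, which has gonality at least $2^{r-2}$ \cite{lazarsfeld}. So Theorem \ref{thm:BT} gives no uniform bound even for this field.

Some hypothesis on $\Gal(L/K)$ is necessary. If $E_1,E_2$ are non-isotrivial curves over $K$ that are not isogenous over $\overline K$, then both of our theorems fail over $K(E_1[2^\infty],E_2[2^\infty])$, whose Galois group has an open pro-$2$ subgroup.
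\end{example}

Our methods are transcendental, and we are not able to answer Question \ref{question} for $\QQ(d^\infty)$ or $\QQ(D_4^\infty)$. For those fields we obtain the weaker statement that congruences of large level cannot be produced by specializing a parameter.

\begin{cor}\label{cor:nf}
Let $k$ be a number field and let $k'/k$ be a Galois extension of exponent $e$, such as $\QQ(D_4^\infty)/\QQ$ with $e=4$. Let $Y/k$ be a smooth geometrically connected curve. Let $E_1,E_2$ be non-isotrivial elliptic curves over $k(Y)$ that are not geometrically isogenous, with $E_1[N]\simeq E_2[N]$ for some $N>N_0(e,2)$. Then for every nonconstant $t\in k(Y)$, only finitely many $y\in Y(k')$ satisfy $t(y)\in k$.
\end{cor}

The main ingredient is an inequality of extremal length type (Theorem \ref{thm:graphs}). It shows that a family of elliptic curves on a Galois cover of $\PP^1$ of exponent $e$ has large monodromy along some graph of bounded hyperbolic length, and that this graph can be chosen not to lie inside any prescribed set of small area. The constants do not depend on the degree or on the number of branch points of the cover. This replaces the analysis of symmetric powers and ramification in \cite{BT}, which is where the gonality enters that argument. Along such a graph, a congruence of large level forces the two families to be close to isogenous. On the other hand, two families that are not isogenous can be close to isogenous only on a set of small area.

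Several of our tools are borrowed. The boundedness of the area cocycle goes back to Milnor and Wood \cite{milnor,wood}, and was used by Bogomolov to prove Szpiro's inequality over $\CC$ \cite{ABKP}. Its additivity under cutting and its vanishing for elementary groups are standard properties of the Toledo invariant \cite{BIW}. Randomly shifted dyadic grids are a familiar device in harmonic analysis. The two lemmas of Section \ref{sec:pairs} are simple forms of results of Bakker and Tsimerman \cite{BT} and of Hwang and To \cite{HT}, and the idea of using the hyperbolic metric of the compactified modular curve in this problem is from \cite{BT}. We include proofs of the versions that we need.

The paper proceeds as follows. Section \ref{sec:monodromy} recalls the relation between monodromy and hyperbolic length, and Section \ref{sec:groups} collects two facts about extensions of finite exponent. In Section \ref{sec:graphs} we prove the extremal length inequality, and in Section \ref{sec:pairs} we bound the area on which two maps to a modular curve are close. Theorem \ref{thm:main} is proved in Section \ref{sec:congruences} and Theorem \ref{thm:image} in Section \ref{sec:image}. Section \ref{sec:consequences} contains the proofs of the corollaries.

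\section{Monodromy representations associated to elliptic curves}\label{sec:monodromy}

Let $C$ be a compact Riemann surface with function field $F$, and let $E/F$ be a non-isotrivial elliptic curve. Let $U\subseteq C$ be the complement of a finite set containing the points of bad reduction. The lattices
\[
\Lambda_x=H_1(E_x,\ZZ),\qquad x\in U,
\]
form a local system $\Lambda$ with monodromy $\rho\colon\pi_1(U)\to\SL_2(\ZZ)$. The Galois module $E[N]$ corresponds to the local system $\Lambda/N\Lambda$, and the image of $G_F$ in $\SL_2(\Zhat)$ is the closure of the image of $\rho$.

We give $\Lambda_x\otimes\RR$ the Euclidean norm which is compatible with the complex structure of $E_x$ and for which $\Lambda_x$ has covolume $1$. Norms of linear maps are operator norms. A point of the upper half-plane $\HH$ is a Euclidean lattice of rank $2$ with a basis, up to similarity. If the linear map matching the bases of two such lattices has singular values $s_1\geq s_2$, then the hyperbolic distance between the two points is
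\begin{equation}\label{eq:distance}
\log(s_1/s_2).
\end{equation}
All hyperbolic metrics have curvature $-1$.

The period map $f\colon\widetilde U\to\HH$ is holomorphic and equivariant for the monodromy. The pullback of the hyperbolic area form therefore descends to a form $\omega$ on $U$, and
\[
0<\int_U\omega=\frac{\pi}{3}\deg j(E)<\infty.
\]
More generally, let $\mu$ be a nonnegative Borel measurable $2$-form on $U$, written $\mu=\lambda^2\,dx\,dy$ in a holomorphic coordinate $z=x+iy$. The {\it $\mu$-length} of a path is the integral of $\lambda\,|dz|$ along it. By \eqref{eq:distance}, the monodromy along a loop at $x$ of $\omega$-length $l$ has norm at most $\exp(l/2)$ on $\Lambda_x$.

We identify $\HH$ with the unit disc $\DD$ when convenient. A subgroup of $\SL_2(\ZZ)$ is {\it elementary} if it has a finite orbit in the closed disc $\overline\DD$. A non-elementary subgroup is Zariski dense in $\SL_2$. Indeed, otherwise a subgroup of finite index would have a complex eigenline, and hence a fixed point in $\overline\DD$. In particular, a non-elementary subgroup spans $M_2(\QQ)$.

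\begin{defn}
A {\bfseries graph} in $U$ is a connected union of finitely many compact smooth arcs that meet only at their endpoints. Its $\mu$-length is the sum of the $\mu$-lengths of the arcs. A graph $\Theta$ is {\bfseries elementary} for $E$ if $\rho(\pi_1(\Theta))$ is elementary.
\end{defn}

\begin{lemma}\label{lem:generators}
Let $\Theta$ be a graph of $\mu$-length at most $l$ and let $x\in\Theta$. Then $\pi_1(\Theta,x)$ is generated by loops of $\mu$-length at most $2l$. Moreover, there is an absolute constant $\varepsilon>0$ such that every graph of $\omega$-length less than $\varepsilon$ is elementary.
\end{lemma}

\begin{proof}
Make $x$ a vertex and choose a spanning tree. The associated generators pass through each edge at most twice. The second assertion now follows from the Margulis lemma for Fuchsian groups, which says that the elements moving a given point of $\HH$ by less than an absolute constant generate an elementary group \cite{beardon}.
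\end{proof}

\begin{lemma}\label{lem:thick}
Suppose that $\Lambda_x$ has a set of automorphisms of norm at most $T$ with no common eigenline in $\Lambda_x\otimes\QQ$. Then there is an isomorphism $\ZZ^2\to\Lambda_x$ such that it and its inverse have norm bounded in terms of $T$.
\end{lemma}

\begin{proof}
Let $v$ be a shortest nonzero vector of $\Lambda_x$. Some $g$ in the set moves the line through $v$, so $1\leq\|v\|\,\|gv\|\leq T\|v\|^2$. Thus $\|v\|\geq T^{-1/2}$, and a reduced basis has the required property.
\end{proof}

\section{Groups and fields of finite exponent}\label{sec:groups}

In this section we reduce to Galois covers of the projective line and record the one property of their groups that we use.

\begin{defn}
A complex function field is of {\bfseries type $e$} if it is a finite Galois extension of exponent $e$ of a rational function field $\CC(t)$.
\end{defn}

\begin{lemma}\label{lem:type}\
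\begin{enumerate}
\item If $K$ has gonality at most $D$ and $L/K$ is Galois of exponent $e$, then every finite extension of $K$ inside $L$ is contained in a field of type $e\cdot D!$.
\item An extension of degree at most $r$ of a field of type $e$ is contained in a field of type $e\cdot r!$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider finite extensions $\CC(t)\subseteq F_1\subseteq F_2$, and suppose that the Galois closures of $F_1/\CC(t)$ and $F_2/F_1$ have exponents $e_1$ and $e_2$. For every $\sigma\in G_{\CC(t)}$ we have $\sigma^{e_1}\in G_{F_1}$, and hence $\sigma^{e_1e_2}\in G_{F_2}$. The same applies to the conjugates of $\sigma$, so the Galois closure of $F_2/\CC(t)$ has exponent $e_1e_2$. Both statements are special cases of this.
\end{proof}

\begin{thm}[Zelmanov \cite{zelmanov1,zelmanov2}]\label{thm:zelmanov}
For each $e$ there is an integer $m(e)$ such that every finite group of exponent dividing $e$ that is generated by four elements has order at most $m(e)$.
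\end{thm}

\begin{remark}
The solution of the restricted Burnside problem is not needed for $K(d^\infty)$ itself. In that case every group we meet is a subgroup of a power of a fixed finite group, of order $s$ say. Four elements of such a power have at most $s^4$ distinct coordinate quadruples, so they generate a group of order at most $s^{s^4}$.
\end{remark}

\section{Short graphs with large monodromy}\label{sec:graphs}

Keep the notation of Section \ref{sec:monodromy}, and assume that $F$ is of type $e$. Let $\pi\colon C\to\PP^1$ be the corresponding Galois cover. After shrinking $U$, we may assume that $U=\pi^{-1}(\PP^1\setminus\Sigma)$ for a finite set $\Sigma$ containing the branch points. Put
\[
m=m(e),\qquad \kappa=120000\,m^2.
\]

\begin{thm}\label{thm:graphs}
Let $\mu$ be a nonnegative Borel measurable $2$-form on $U$ with
\[
\int_U\mu<\frac1\kappa\int_U\omega.
\]
Then $U$ contains a non-elementary graph of $\mu$-length less than $1$.
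\end{thm}

To prove this we write $\int_U\omega$ as a sum of bounded terms indexed by graphs, in such a way that the elementary graphs contribute nothing. We then count the graphs in the sum that have $\mu$-length at least $1$.

\subsection{The area enclosed by a loop.}
For $\xi\in\overline\DD$, define a function and a $1$-form on $\DD$ by
\[
u_\xi(z)=\log\frac{|1-\bar\xi z|^2}{1-|z|^2},\qquad \eta_\xi=*\,du_\xi .
\]
Since $\Delta u_\xi=4(1-|z|^2)^{-2}$, the form $d\eta_\xi$ is the hyperbolic area form. If $g(z)=(az+b)/(\bar bz+\bar a)$ with $|a|^2-|b|^2=1$, then $u_{g\xi}(gz)=u_\xi(z)-2\log|\bar b\xi+\bar a|$. Therefore
\begin{equation}\label{eq:equivariant}
g^*\eta_{g\xi}=\eta_\xi .
\end{equation}
The hyperbolic norm of $\eta_\xi$ at $z=0$ is $|\xi|$, so by \eqref{eq:equivariant} it is at most $1$ everywhere. Finally, $\eta_\xi-\eta_0=2\,d\arg(1-\bar\xi z)$, and $1-\bar\xi z$ has positive real part. Hence
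\begin{equation}\label{eq:bounded}
\Big|\int_\beta(\eta_\xi-\eta_0)\Big|\leq2\pi\qquad\text{for every path $\beta$ in $\DD$.}
\end{equation}

Let $\gamma$ be a piecewise smooth loop in $U$ and let $\widetilde\gamma$ be a lift to $\widetilde U$. The deck transformation joining the ends of $\widetilde\gamma$ acts on $\DD$ through the monodromy, and has a fixed point $\xi\in\overline\DD$. Define
\[
\alpha(\gamma)=\int_{\widetilde\gamma}f^*\eta_\xi .
\]
Write $\widetilde{\gamma^n}$ for the lift of $\gamma^n$ that begins with $\widetilde\gamma$. By \eqref{eq:equivariant} and \eqref{eq:bounded},
\begin{equation}\label{eq:limit}
\alpha(\gamma)=\lim_{n\to\infty}\frac1n\int_{\widetilde{\gamma^n}}f^*\eta_{\xi'}\qquad\text{for every }\xi'\in\overline\DD .
\end{equation}
It follows that $\alpha(\gamma)$ does not depend on the fixed point, the lift, or the starting point of the loop.

\begin{lemma}\label{lem:stokes}
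Let $V\subset C$ be a closed topological disc with piecewise smooth boundary contained in $U$. If $V\setminus U$ has at most one point, then $\alpha(\partial V)=\int_{V\cap U}\omega$.
\end{lemma}

\begin{proof}
The boundary generates $\pi_1(V\cap U)$. So for $\xi$ fixed by its monodromy, $f^*\eta_\xi$ descends to a primitive of $\omega$ on $V\cap U$. If $V\subset U$ we conclude by Stokes' theorem. Otherwise we first remove a small disc around the puncture. The integral of the primitive over the new boundary circle is at most the $\omega$-length of that circle in absolute value. By the Schwarz--Pick lemma this is at most its length in the hyperbolic metric of a fixed punctured disc, which tends to $0$.
\end{proof}

\begin{lemma}\label{lem:milnor}
Let $\gamma_1,\dots,\gamma_r$ be closed edge paths in a graph $\Theta$, which together make $n$ steps along edges. Suppose that $\sum\epsilon_i\gamma_i=0$ as a $1$-chain, where $\epsilon_i=\pm1$. Then
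\[
\Big|\sum_i\epsilon_i\alpha(\gamma_i)\Big|\leq4\pi n,
\]
and the sum is $0$ if $\Theta$ is elementary.
\end{lemma}

\begin{proof}
Choose one lift of each edge of $\Theta$, and let $c$ be the $1$-cochain obtained by integrating $f^*\eta_0$ over these lifts. By \eqref{eq:equivariant} and \eqref{eq:bounded}, a different lift of an edge changes the integral by at most $2\pi$. So if $\gamma_i$ makes $n_i\geq1$ steps, one more use of \eqref{eq:bounded} gives
\[
|\alpha(\gamma_i)-c(\gamma_i)|\leq2\pi(n_i+1)\leq4\pi n_i .
\]
Since $\sum\epsilon_ic(\gamma_i)=0$, the inequality follows.

Now suppose that $\Theta$ is elementary. The stabilizer of a component of its preimage in $\widetilde U$ has a finite orbit in $\overline\DD$. Let $\eta$ be the average of the forms $\eta_\xi$ over this orbit. Then $f^*\eta$ descends to $\Theta$, and by \eqref{eq:limit} its integral over $\gamma_i$ is $\alpha(\gamma_i)$. Integration is additive on chains, so the sum vanishes.
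\end{proof}

\subsection{Subdividing the sphere.}
Choose the coordinate $z$ on $\PP^1$ so that $\Sigma$ lies in the open square $(0,1)^2\subset\RR^2=\CC$. For $w\in[0,1]^2$ let $Q_0=w+[-1,1]^2$, a square containing $\Sigma$ in its interior. Dividing repeatedly into four equal squares produces the squares of {\it level} $j=0,1,2,\dots$, which have side $s_j=2^{1-j}$. For $j\geq1$ their boundaries lie in the grid
\[
Z_j=w+\big((s_j\ZZ\times\RR)\cup(\RR\times s_j\ZZ)\big).
\]
We only consider those $w$ for which no $Z_j$ meets $\Sigma$. This excludes a set of measure zero.

The {\it window} $W_Q$ of a square $Q$ is the union of the boundaries of the four squares into which $Q$ is divided. It has $12$ edges, and its fundamental group is free of rank $4$. A {\it lifted window} is a connected component $\Theta$ of $\pi^{-1}(W_Q)$ for some $Q$. The degree of the covering $\Theta\to W_Q$ is the order of the image of $\pi_1(W_Q)$ in the Galois group of $\pi$. By Theorem \ref{thm:zelmanov},
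\begin{equation}\label{eq:degree}
\deg(\Theta\to W_Q)\leq m .
\end{equation}
This is the only place in the proof where the exponent is used.

\begin{lemma}\label{lem:many}
The number of non-elementary lifted windows is at least $(96\pi m)^{-1}\int_U\omega$.
\end{lemma}

\begin{proof}
For a square $Q$, orient $\partial Q$ counterclockwise, and let $A(Q)$ be the sum of $\alpha(\gamma)$ over the components $\gamma$ of $\pi^{-1}(\partial Q)$. Choose $J$ so large that each square of level $J$ contains at most one point of $\Sigma$. The preimage of such a square is a disjoint union of discs to which Lemma \ref{lem:stokes} applies. So is the preimage of the closure of $\PP^1\setminus Q_0$, whose boundary carries the opposite orientation. Hence
\[
\int_U\omega=\sum_{Q\text{ of level }J}A(Q)-A(Q_0)
=\sum_{Q\text{ of level}<J}\Big(\sum_{Q'}A(Q')-A(Q)\Big),
\]
where $Q'$ runs over the four squares into which $Q$ is divided.

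Fix $Q$, and group the loops in the corresponding term according to the component $\Theta$ of $\pi^{-1}(W_Q)$ that contains them. The chain $\sum_{Q'}\partial Q'-\partial Q$ is zero, and its five loops make $16+8=24$ steps in $W_Q$. So the signed sum of the loops in $\Theta$ is zero as a chain, and by \eqref{eq:degree} these loops make at most $24m$ steps. By Lemma \ref{lem:milnor}, the contribution of $\Theta$ is at most $96\pi m$, and it is $0$ if $\Theta$ is elementary.
\end{proof}

\subsection{Counting the long windows.}

\begin{lemma}\label{lem:few}
For a suitable $w$, the number of lifted windows of $\mu$-length at least $1$ is at most $384\,m\int_U\mu$.
\end{lemma}

\begin{proof}
Use $z\circ\pi$ as a local coordinate on $U\setminus\pi^{-1}(\infty)$ and write $\mu=\lambda^2\,dx\,dy$. For $j\geq1$, let $\lambda_j$ be equal to $\lambda$ where $\lambda>1/(24ms_j)$, and equal to $0$ elsewhere.

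Let $\Theta$ be a lifted window over a square of level $j-1$. By \eqref{eq:degree} its Euclidean length is at most $12ms_j$, so $\int_\Theta(\lambda-\lambda_j)\,|dz|\leq1/2$. If $\Theta$ has $\mu$-length at least $1$, it follows that $\int_\Theta\lambda_j\,|dz|\geq1/2$. Each edge of the grid $Z_j$ belongs to the windows of at most two squares of level $j-1$. The number we want to bound is therefore at most
\begin{equation}\label{eq:count}
4\sum_{j\geq1}\int_{\pi^{-1}(Z_j)}\lambda_j\,|dz| .
\end{equation}

Now let $w$ be uniformly distributed in $[0,1]^2$. As $1/s_j$ is an integer, both coordinates of $w$ are uniformly distributed modulo $s_j$. By Tonelli's theorem, the mean of \eqref{eq:count} is
\[
4\sum_{j\geq1}\frac{2}{s_j}\int\lambda_j\,dx\,dy
=8\int\lambda\Big(\sum_{j\,:\,1/s_j<24m\lambda}\frac1{s_j}\Big)dx\,dy .
\]
The inner sum is a geometric progression with ratio $2$, so it is at most $48m\lambda$. Thus the mean is at most $384\,m\int_U\mu$, and we choose $w$ so that \eqref{eq:count} does not exceed its mean.
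\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graphs}]
Suppose that every non-elementary graph has $\mu$-length at least $1$. Lemmas \ref{lem:many} and \ref{lem:few} then give
\[
\int_U\omega\leq96\pi m\cdot384\,m\int_U\mu\leq\kappa\int_U\mu,
\]
contrary to the hypothesis.
\end{proof}

\section{Pairs of maps to $X(M)$}\label{sec:pairs}

Let $M\geq30$, let $Y(M)=\Gamma(M)\backslash\HH$, and let $X(M)$ be its compactification. Each of these has its own complete hyperbolic metric, and we write $\sigma_Y$ and $\sigma_X$ for the area forms. The cover $X(M)\to X(1)$ is Galois with ramification indices $2$, $3$ and $M$. The Schwarz--Pick lemma and the Gauss--Bonnet formula give
\begin{equation}\label{eq:compare}
\sigma_X\leq\sigma_Y\ \text{ on }Y(M),\qquad
\int(\sigma_Y-\sigma_X)=\frac6M\int\sigma_Y .
\end{equation}
We work with $X(M)$ rather than $Y(M)$ because of the following lemma, a weak form of a result in \cite[\S3]{BT}.

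\begin{lemma}\label{lem:radius}
The injectivity radius of $X(M)$ tends to infinity with $M$.
\end{lemma}

\begin{proof}
The surface $X(M)$ is tiled by triangles with angles $\pi/2$, $\pi/3$ and $\pi/M$. The triangles around a cusp form a regular polygon whose inradius $r$ satisfies $\cosh r=1/(2\sin(\pi/M))>\cosh2$. So the discs of radius $2$ about the cusps are embedded and disjoint.

Take a closed geodesic of length $l$ in $X(M)$. Whenever it crosses a disc of radius $1$ about a cusp, replace the chord by the shorter boundary arc. This preserves the homotopy class and multiplies the length by at most an absolute constant. Around each point of the new loop, a hyperbolic disc of radius $1$ maps by a holomorphic local isometry into $X(M)$ and avoids the cusps. By the Schwarz--Pick lemma, the metric of $Y(M)$ at that point is at most $\coth(1/2)$ times the metric of $X(M)$. So the new loop has length at most $cl$ in $Y(M)$, with $c$ absolute.

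This loop is not contractible in $X(M)$, so it represents a hyperbolic element of $\Gamma(M)$. The trace of that element is congruent to $2$ modulo $M$ and is not $2$. Hence $2\cosh(cl/2)\geq M-2$.
\end{proof}

The next lemma is a volume estimate of the kind introduced by Hwang and To \cite{HT}.

\begin{lemma}\label{lem:repulsion}
Let $r\geq2$ and $S>0$. Let $X$ be a compact hyperbolic Riemann surface with area form $\sigma$ and injectivity radius greater than $r+S$. Let $C'$ be a compact connected Riemann surface and let $\Phi,\Psi\colon C'\to X$ be distinct maps, with $\Phi$ holomorphic and $\Psi$ holomorphic or antiholomorphic. Put $\nu=\Phi^*\sigma+\Psi^*\sigma$, and let $d(x)$ be the distance from $\Phi(x)$ to $\Psi(x)$. Then
\[
\int_{\{d\leq r\}}\nu\leq\frac3S\int_{C'}\nu .
\]
\end{lemma}

\begin{proof}
On the open set where $d$ is less than the injectivity radius, $d$ is locally the distance between suitable lifts $\varphi,\psi$ of $\Phi,\Psi$ to $\DD$. We have
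\[
\sinh^2\frac d2=\frac{|\varphi-\psi|^2}{(1-|\varphi|^2)(1-|\psi|^2)},\qquad
\cosh^2\frac d2=\frac{|1-\varphi\bar\psi|^2}{(1-|\varphi|^2)(1-|\psi|^2)} .
\]
Put $v=\log\sinh^2(d/2)$ if $\Psi$ is holomorphic, and $v=\log\cosh^2(d/2)$ otherwise. In each case the relevant numerator is the squared modulus of a holomorphic function that is not identically zero. Therefore $\Delta v\,dx\,dy\geq\nu$ as measures.

Let $\chi$ be the function of $d$ which is $1$ for $d\leq r$, is $0$ for $d\geq r+S$, and is linear in between. For $d\geq r$ the derivative of $v$ with respect to $d$ is at most $\coth1$, and $|\nabla d|^2\,dx\,dy\leq2\nu$. Integration by parts gives
\[
\int_{\{d\leq r\}}\nu\leq\int\chi\,\Delta v\,dx\,dy
=-\int\nabla\chi\cdot\nabla v\,dx\,dy
\leq\frac{2\coth1}{S}\int_{C'}\nu,
\]
and $2\coth1<3$.
\end{proof}

\section{Determining the possible congruences}\label{sec:congruences}

We now prove Theorem \ref{thm:main}. Throughout this section $E_1$ and $E_2$ are non-isotrivial elliptic curves over $F=\CC(C)$ with good reduction on $U$. They have local systems $\Lambda_1,\Lambda_2$ and area forms $\omega_1,\omega_2$. We label them so that
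\[
a:=\int_U\omega_1\geq\int_U\omega_2 .
\]
We are given an isomorphism of local systems $\phi\colon\Lambda_1/N\Lambda_1\to\Lambda_2/N\Lambda_2$.

\begin{defn}
For a divisor $M$ of $N$ and a real number $H\geq1$, let $\Omega(M,H)$ be the set of $x\in U$ for which there are a homomorphism $u\colon\Lambda_{1,x}\to\Lambda_{2,x}$ and a unit $c\in(\ZZ/M\ZZ)^\times$ with
\[
\|u\|^2\leq H\qquad\text{and}\qquad u\equiv c\phi\pmod M .
\]
\end{defn}

This is a closed subset of $U$. The map $u$ is not required to be complex linear, so it need not come from an isogeny. We first show that every short non-elementary graph lies in such a set.

\begin{prop}\label{prop:inside}
For each $R>0$ there are positive integers $\delta$, $H$ and $N_1$, depending only on $R$, with the following property. Suppose that $N>N_1$ and put $M=N/\gcd(N,\delta)$. Then every graph of $(\omega_1+\omega_2)$-length at most $R$ that is non-elementary for $E_1$ is contained in $\Omega(M,H)$.
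\end{prop}

\begin{proof}
Let $\Theta$ be such a graph and let $x\in\Theta$. The monodromy of $\Theta$ on $\Lambda_{1,x}$ spans a $4$-dimensional matrix algebra, so the words of length at most $3$ in the generators from Lemma \ref{lem:generators} already span it. Choose four of these words that give a basis. Let $A_1,\dots,A_4$ be their monodromies on $\Lambda_{1,x}$, and $B_1,\dots,B_4$ their monodromies on $\Lambda_{2,x}$. All eight have norm at most $T=\exp(3R)$, and
\[
\phi A_i\equiv B_i\phi\pmod N .
\]
The integers $\tr(A_iA_j)$ and $\tr(B_iB_j)$ are congruent modulo $N$ and have absolute value at most $2T^2$. If $N>4T^2$ they are equal. Since the trace form is nondegenerate, the $B_i$ are then linearly independent too.

Lemma \ref{lem:thick} now applies to both lattices. We use it to identify each of them with $\ZZ^2$, changing norms by a factor bounded in terms of $R$. The tuple $(A_i,B_i)_i$ then belongs to a finite set that depends only on $R$, and so does the linear map
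\[
\mathcal D\colon M_2(\ZZ)\to M_2(\ZZ)^4,\qquad \mathcal D(u)=(uA_i-B_iu)_i .
\]
Let $\delta$ be a common multiple of the nonzero elementary divisors of all the possible maps $\mathcal D$. Lift $\phi$ to an integer matrix. As $\mathcal D(\phi)\equiv0\pmod N$, the Smith normal form shows that
\begin{equation}\label{eq:smith}
\delta\phi\in\ker\mathcal D+NM_2(\ZZ).
\end{equation}
If $N>\delta$ then $\delta\phi\not\equiv0\pmod N$, and so $\ker\mathcal D\neq0$.

The kernel of any $u\in\ker\mathcal D$ is stable under all the $A_i$, so a nonzero $u$ is invertible over $\QQ$. If $u'$ is another element of $\ker\mathcal D$, then $u^{-1}u'$ commutes with all the $A_i$ and is a scalar. Hence $\ker\mathcal D=\ZZ u$ for a primitive matrix $u$. There are finitely many possibilities for $u$, so $\|u\|^2\leq H$ in the original norms, with $H$ depending only on $R$.

By \eqref{eq:smith} we have $\delta\phi\equiv bu\pmod N$ for some integer $b$. Put $g=\gcd(N,\delta)$. Since $u$ is primitive, $g$ divides $b$, and
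\[
(\delta/g)\,\phi\equiv(b/g)\,u\pmod M .
\]
Here $\delta/g$ is prime to $M$ and $\phi$ is invertible, so $b/g$ is a unit modulo $M$ as well. Thus $x\in\Omega(M,H)$.
\end{proof}

Next we show that $\Omega(M,H)$ is small unless $\phi$ comes from an isogeny.

\begin{prop}\label{prop:small}
For each $H\geq1$ and $\theta>0$ there is a constant $M_0\geq30$, depending only on $H$ and $\theta$, with the following property. If $M>M_0$ is a prime power dividing $N$, then either
\begin{enumerate}
\item some isogeny $E_1\to E_2$ over $\overline F$ restricts on $E_1[M]$ to a unit multiple of $\phi$, or
\item $\displaystyle\int_{\Omega(M,H)}\omega_1<\theta a$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that (1) fails. Choose a connected finite unramified cover $U'\to U$, of degree $q$ say, on which $\Lambda_1/M\Lambda_1$ and all $\Lambda_2/n\Lambda_2$ with $n\leq H$ are constant. Let $C'$ be its compactification. Fix a basis $(P,Q)$ of $\Lambda_1/M\Lambda_1$ with intersection number $1$. The triple $(E_1,P,Q)$ defines a nonconstant holomorphic map $\Phi\colon C'\to X(M)$ with $\Phi^*\sigma_Y=\omega_1$.

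Over $U'$, every sublattice of index $n\leq H$ in a fiber of $\Lambda_2$ extends to a local subsystem $\Lambda'$. This is the local system of an elliptic curve $E'$ with an isogeny $E'\to E_2$ of degree $n$. If $n$ is prime to $M$, then $\Lambda'/M\Lambda'=\Lambda_2/M\Lambda_2$. Call a pair $(\Lambda',c)$ with $c\in(\ZZ/M\ZZ)^\times$ {\it admissible} if $n$ is prime to $M$ and the basis $(c\phi P,c\phi Q)$ has intersection number $\pm1$ for the pairing of $\Lambda'$. The last condition says that $c^2\det\phi\equiv\pm n\pmod M$. As $M$ is a prime power, it allows at most $8$ values of $c$. There are at most $H^2$ sublattices of index at most $H$, so there are at most $8H^2$ admissible pairs.

Each admissible pair defines a map $\Psi\colon C'\to X(M)$ with $\Psi^*\sigma_Y=\omega_2$. If the intersection number is $1$, then $\Psi$ is the holomorphic map classifying $(E',c\phi P,c\phi Q)$. If it is $-1$, we take the same Euclidean lattices and level structure with the opposite orientation. In that case $\Psi$ is antiholomorphic, being the map classifying $(E',c\phi P,-c\phi Q)$ followed by the reflection of $X(M)$ induced by $\tau\mapsto-\bar\tau$.

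No such $\Psi$ is equal to $\Phi$. If it were, it would be of the holomorphic kind. Since $Y(M)$ is a fine moduli space, we would obtain an isomorphism $(E_1,P,Q)\simeq(E',c\phi P,c\phi Q)$. Composing with $E'\to E_2$ would give an isogeny as in (1).

Let $\Omega'\subseteq U'$ be the preimage of $\Omega(M,H)$. Take $x\in\Omega'$, with $u$ and $c$ as in the definition. The lattice $\Lambda'_x=u\Lambda_{1,x}$ has index $|\det u|\leq H$, and this index is prime to $M$. The map $u$ carries a basis of $\Lambda_{1,x}$ lifting $(P,Q)$ to a basis of $\Lambda'_x$ lifting $(c\phi P,c\phi Q)$. So $(\Lambda',c)$ is admissible. The ratio of the singular values of $u$ is $\|u\|^2/|\det u|\leq H$. By \eqref{eq:distance} and \eqref{eq:compare}, the corresponding point $\Psi(x)$ lies within distance $r=\max(2,\log H)$ of $\Phi(x)$ in $X(M)$.

Choose $S$ with $48H^2/S<\theta/2$. By Lemma \ref{lem:radius}, we can choose $M_0$ so that $M>M_0$ implies that $6/M<\theta/2$ and that $X(M)$ has injectivity radius greater than $r+S$. Applying Lemma \ref{lem:repulsion} to each admissible pair gives
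\[
\int_{\Omega'}\Phi^*\sigma_X\leq8H^2\cdot\frac3S\int_{U'}(\omega_1+\omega_2)\leq\frac{48H^2}{S}\,qa .
\]
By \eqref{eq:compare}, the form $\omega_1-\Phi^*\sigma_X$ is nonnegative and its integral over $U'$ is $6qa/M$. Adding these and dividing by $q$ gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A large integer has a large prime power divisor, so we may assume that $N$ is a prime power. The two curves and the isomorphism $\phi\colon E_1[N]\to E_2[N]$ are defined over a finite extension of $K$ inside $L$. By Lemma \ref{lem:type}, this extension lies in a field $F$ of type $e\cdot D!$. Choose $U$ as in Section \ref{sec:graphs} so that both curves have good reduction on it. The statement is symmetric in the two curves, so we may label them as above.

Let $\kappa$ be the constant of Theorem \ref{thm:graphs} for type $e\cdot D!$, and let $\varepsilon$ be as in Lemma \ref{lem:generators}. Put
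\[
R=2\sqrt\kappa,\qquad\theta=\frac{\varepsilon^2}{2\kappa}.
\]
Take $\delta$, $H$ and $N_1$ from Proposition \ref{prop:inside}, and then $M_0$ from Proposition \ref{prop:small}. All of these depend only on $e$ and $D$. Assume that $N>\max(N_1,\delta M_0)$, so that $M=N/\gcd(N,\delta)>M_0$, and write $\Omega=\Omega(M,H)$.

Suppose that alternative (2) of Proposition \ref{prop:small} holds. The form
\[
\mu=R^{-2}(\omega_1+\omega_2)+\varepsilon^{-2}\,\mathbf 1_\Omega\,\omega_1
\]
then satisfies
\[
\int_U\mu<\frac{2a}{4\kappa}+\frac{a}{2\kappa}=\frac a\kappa .
\]
By Theorem \ref{thm:graphs} there is a graph $\Theta$ of $\mu$-length less than $1$ that is non-elementary for $E_1$. Its $(\omega_1+\omega_2)$-length is less than $R$, so $\Theta\subseteq\Omega$ by Proposition \ref{prop:inside}. But $\mu\geq\varepsilon^{-2}\omega_1$ on $\Omega$, so $\Theta$ has $\omega_1$-length less than $\varepsilon$. This contradicts Lemma \ref{lem:generators}.

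Hence there is an isogeny $\psi\colon E_1\to E_2$ over $\overline L$ that restricts to $c\phi$ on $E_1[M]$, for a unit $c$. Non-isotrivial curves have no complex multiplication, so $\Hom_{\overline L}(E_1,E_2)\simeq\ZZ$, and each element of $G_L$ sends $\psi$ to $\pm\psi$. It also fixes $c\phi$, and $c\phi\neq-c\phi$ because $M>2$. Therefore $\psi$ is defined over $L$.
\end{proof}

\section{Determining the image of Galois}\label{sec:image}

In this section we prove Theorem \ref{thm:image}. The image of $G_L$ is the intersection of the images of $G_F$, as $F$ runs over the finite extensions of $K$ in $L$. These images form a directed family, so it is enough to bound the index of each of them. Enlarging $F$ can only increase the index. By Lemma \ref{lem:type}, after changing $e$, we may therefore work over a field $F$ of type $e$.

Let $\mathcal H\subseteq\SL_2(\Zhat)^n$ be the image of $G_F$, and let $\mathcal H_\ell$ be its projection to $\SL_2(\ZZ_\ell)^n$. For the rest of the section, ``bounded'' means bounded in terms of $n$ and $e$. Apart from the uses of Theorems \ref{thm:main} and \ref{thm:graphs}, the argument follows the group theory of Serre \cite{serre} and Ribet \cite{ribet}.

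\subsection{The case when $n=1$.}

\begin{prop}\label{prop:one}
For a non-isotrivial elliptic curve over $F$, the image of $G_F$ in $\SL_2(\Zhat)$ has index at most a constant $B_1=B_1(e)$.
\end{prop}

\begin{proof}
Apply Theorem \ref{thm:graphs} with $\mu=\omega/(2\kappa)$. We obtain a non-elementary graph of $\omega$-length less than $\sqrt{2\kappa}$. By Lemmas \ref{lem:generators} and \ref{lem:thick}, its monodromy group is generated, in a suitable basis, by matrices with bounded entries. So it is one of finitely many Zariski dense subgroups of $\SL_2(\ZZ)$, from a list that depends only on $e$. By strong approximation \cite{MVW}, the closure of a finitely generated Zariski dense subgroup of $\SL_2(\ZZ)$ has finite index in $\SL_2(\Zhat)$.
\end{proof}

To pass from pairs of curves to $n$ curves we use the following standard fact \cite{ribet}.

\begin{lemma}\label{lem:ribet}
A subgroup of a finite product of perfect groups that surjects onto each factor and each pair of factors is the whole product. The same holds for perfect Lie algebras.
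\end{lemma}

\begin{proof}
Fix $i$. For each $j\neq i$, the kernel of the $j$th projection is a normal subgroup that surjects onto the $i$th factor. The iterated commutator of these kernels still surjects onto the $i$th factor, and it is trivial in all the others. For Lie algebras, use brackets of ideals.
\end{proof}

\subsection{The case when $\ell$ is large.}

\begin{prop}\label{prop:large}
There is a bounded $\ell_0\geq5$ such that $\mathcal H_\ell=\SL_2(\ZZ_\ell)^n$ for all primes $\ell>\ell_0$.
\end{prop}

\begin{proof}
Take $\ell_0=\max(5,B_1,N_0(2e,1))$. The group $\SL_2(\FF_\ell)$ is generated by elements of order $\ell$, so it has no proper subgroup of index less than $\ell$. By Proposition \ref{prop:one}, each representation $\bar\rho_i\colon G_F\to\SL_2(\FF_\ell)$ is surjective.

Suppose that $(\bar\rho_i,\bar\rho_j)$ is not surjective for some $i\neq j$. By Goursat's lemma, the two projective representations differ by an automorphism of $\PSL_2(\FF_\ell)$. Every such automorphism is induced by a matrix $u\in\GL_2(\FF_\ell)$. So $\bar\rho_j=\chi\cdot u\bar\rho_iu^{-1}$ for a character $\chi\colon G_F\to\{\pm1\}$. By Lemma \ref{lem:type}, $E_i[\ell]\simeq E_j[\ell]$ over a field of type $2e$, which contradicts Theorem \ref{thm:main}.

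By Lemma \ref{lem:ribet}, $\mathcal H_\ell$ surjects onto $\SL_2(\FF_\ell)^n$. For $\ell\geq5$, no proper closed subgroup of $\SL_2(\ZZ_\ell)$ surjects onto $\SL_2(\FF_\ell)$ \cite[IV.3.4]{serrebook}. Thus the kernel of reduction lies in the Frattini subgroup of each factor, and hence in that of the product. The claim follows.
\end{proof}

\subsection{The case when $\ell$ is fixed.}

\begin{prop}\label{prop:fixed}
For each prime $\ell$, the index of $\mathcal H_\ell$ in $\SL_2(\ZZ_\ell)^n$ is bounded in terms of $n$, $e$ and $\ell$.
\end{prop}

\begin{proof}
Let $\mathcal K_k\subset\SL_2(\ZZ_\ell)^n$ be the kernel of reduction modulo $\ell^k$. Suppose that there is a sequence of fields of type $e$, and of tuples of curves over them, whose images $\mathcal H^{(s)}$ have index tending to infinity. After passing to a subsequence, the image of $\mathcal H^{(s)}$ modulo $\ell^k$ is eventually constant for each $k$. Let $\mathcal H^\infty$ be the inverse limit of these eventual images.

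The group $\mathcal H^\infty$ is not open. Indeed, suppose that it contains $\mathcal K_k$ with $k\geq2$. For large $s$, the group $\mathcal H^{(s)}\cap\mathcal K_k$ then surjects onto $\mathcal K_k/\mathcal K_{k+1}$, which is the Frattini quotient of $\mathcal K_k$. So $\mathcal H^{(s)}\supseteq\mathcal K_k$, contrary to our assumption.

The Lie algebra of $\mathcal H^\infty$ is therefore a proper subalgebra of $\mathfrak{sl}_2(\QQ_\ell)^n$. By Proposition \ref{prop:one} it surjects onto each factor. By Lemma \ref{lem:ribet} and Goursat's lemma, its projection to some pair of factors $i\neq j$ is the graph of an automorphism of $\mathfrak{sl}_2(\QQ_\ell)$. This automorphism is conjugation by a matrix $u\in M_2(\ZZ_\ell)$ of nonzero determinant. Hence there is a $k_0$ such that
\[
h_ju=uh_i\qquad\text{for all }(h_1,\dots,h_n)\in\mathcal H^\infty\cap\mathcal K_{k_0}.
\]

Choose $v\geq0$ with $\ell^vu^{-1}$ integral, and let $k>\max(k_0,v)$. For large $s$, each element of $\mathcal H^{(s)}\cap\mathcal K_{k_0}$ is congruent modulo $\ell^k$ to an element of $\mathcal H^\infty\cap\mathcal K_{k_0}$. It therefore satisfies
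\[
u^{-1}h_ju\equiv h_i\pmod{\ell^{k-v}} .
\]
This subgroup is the image of Galois over an extension of degree at most $\ell^{3nk_0}$. By Lemma \ref{lem:type}, that extension lies in a field $F'$ whose type does not depend on $k$ or $s$. Over $F'$ the lattice $u\ZZ_\ell^2\subseteq T_\ell E_j$ is Galois stable. So it is the Tate module of a curve $E_j'$ isogenous to $E_j$, and $E_j'[\ell^{k-v}]\simeq E_i[\ell^{k-v}]$. For large $k$ this contradicts Theorem \ref{thm:main}.
\end{proof}

\subsection{Combining the primes.}

\begin{proof}[Proof of Theorem \ref{thm:image}]
Let $\mathcal H_{\leq x}$ be the projection of $\mathcal H$ to $\prod_{\ell\leq x}\SL_2(\ZZ_\ell)^n$. The elements of $\mathcal H_{\leq\ell_0}$ that are trivial modulo every prime $\ell\leq\ell_0$ form a subgroup of bounded index. This subgroup is closed in a product of pro-$\ell$ groups for distinct $\ell$, so it is the product of its projections. These projections have bounded index by Proposition \ref{prop:fixed}. Hence $\mathcal H_{\leq\ell_0}$ has bounded index.

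Now let $\ell>\ell_0$. Every nontrivial finite continuous quotient of $\SL_2(\ZZ_\ell)^n$ surjects onto $\PSL_2(\FF_\ell)$, and so has order divisible by $\ell$. On the other hand, $\ell$ does not divide $p(p^2-1)$ for any prime $p<\ell$. By Goursat's lemma and Proposition \ref{prop:large},
\[
\mathcal H_{\leq\ell}=\mathcal H_{\leq\ell-1}\times\SL_2(\ZZ_\ell)^n .
\]
By induction, and because $\mathcal H$ is closed, $\mathcal H$ has the same index as $\mathcal H_{\leq\ell_0}$.
\end{proof}

\section{Torsion subgroups, Brauer groups and specializations}\label{sec:consequences}

\begin{proof}[Proof of Corollary \ref{cor:torsion}]
Let $B$ be a bound from Theorem \ref{thm:image} valid for $n=1$ and $n=2$, and put $b=B!$. A subgroup of index at most $B$ contains the $b$th power of every element. So, in any basis, the image of $G_L$ attached to $E$ contains
\[
g_1=\begin{pmatrix}1&b\\0&1\end{pmatrix}\qquad\text{and}\qquad g_2=\begin{pmatrix}1&0\\b&1\end{pmatrix}.
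\]
A torsion point fixed by both is killed by $b$, so $\#E(L)_\tor\leq b^2$. Given a Galois stable cyclic subgroup of order $N$, choose the basis so that the first vector generates it. Stability under $g_2$ then gives $N\mid b$. This proves (1).

In (2), the image of $G_L$ contains $(g_1,1)$ and $(g_2,1)$. An equivariant homomorphism $E_1[N]\to E_2[N]$ therefore vanishes on the images of $g_1-1$ and $g_2-1$, and so is killed by $b$. Hence
\[
\#\Hom_{G_L}(E_1[N],E_2[N])\leq b^4\qquad\text{for every }N.
\]
By Skorobogatov and Zarhin \cite{SZ}, for geometrically non-isogenous curves and for either choice of $X$ there is an isomorphism of Galois modules $\Br(X_{\overline L})[N]\simeq\Hom(E_1[N],E_2[N])$. As the Brauer group is torsion, this proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nf}]
Let $\widehat F$ be the Galois closure of $k(Y)/k(t)$, with group $G$, and let $G_1=\Gal(\widehat F/k(Y))$. Let $y\in Y(k')$ be a point with $t(y)\in k$ such that $t(y)$ is not a branch point of $\widehat F/k(t)$. Choose a place $\widehat y$ of $\widehat F$ above $y$, and let $J\subseteq G$ be its decomposition group. Then $J\simeq\Gal(k(\widehat y)/k)$, and the fixed field of $J\cap G_1$ in $k(\widehat y)$ is $k(y)$. Let $J_0$ be the largest normal subgroup of $J$ contained in $G_1$. Since $k(y)\subseteq k'$, the group $J/J_0$ has exponent dividing $e$. Moreover, $\widehat y$ restricts to a $k$-rational place of $\widehat F^J$.

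If there are infinitely many such points $y$, then one subgroup $J$ occurs for infinitely many values of $t(y)$. The field $\widehat F^J$ then has infinitely many rational places. By Faltings's theorem \cite{faltings} it has genus at most $1$, and hence gonality at most $2$. The extension $\widehat F^{J_0}/\widehat F^J$ is Galois of exponent $e$, and $\widehat F^{J_0}$ contains $k(Y)$. After extending constants to $\CC$, Theorem \ref{thm:main} with $D=2$ shows that $E_1$ and $E_2$ are geometrically isogenous, which is a contradiction.
\end{proof}

\end{document}
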